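# HOLOMORPHIC SPHERES IN FANO VARIETIES: EXISTENCE AND INSTABILITY

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cohen, Jones and Segal asked for which targets $X$ the based holomorphic spheres of high degree model the double loop space $\Omega^2X$. Positivity of $c_1$ is the expected source of this behaviour, and rational connectedness is the first thing to ask of it. We prove that the smooth locus of every complex Fano variety with klt singularities is rationally connected. This is a conjecture of Keel and McKernan, who proved it for surfaces. It implies Campana's conjecture on Fano orbifolds, and it shows that free spheres span the nef cone of curves of a Fano manifold. We then show that the finite degree form of the Cohen–Jones–Segal conjecture is false, even for the main component of the space of spheres. For the quintic del Pezzo threefold this component has nonzero rational $H^4$ in every large degree, while $H^4(\Omega^2X;\mathbb Q)=0$.

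## INTRODUCTION

Let $U$ be a connected smooth complex algebraic variety, not necessarily compact, with a base point $x_0$. We are concerned with the space

$$Hol_{x_0}(\mathbb P^1,U)=\{f:\mathbb P^1\to U \text{ holomorphic},\ f(\infty)=x_0\}\subset\Omega^2U$$

and with its evaluation map $E(f)=f(0)$. A superscript will indicate the homology class or degree of $f$. Segal [21] proved that for $U=\mathbb P^n$ the inclusion is a homotopy equivalence through a range which grows with the degree. Cohen, Jones and Segal [6] asked which other targets behave in this way. They worked under a positivity hypothesis on $c_1$, and proposed that the answer is governed by $E$. The least one can ask of $E$ is that its general fiber be nonempty.

**Definition 1.** We call $U$ *rationally connected* if two general points lie on the image of a holomorphic map $\mathbb P^1\to U$. A *Fano variety* is a normal complex projective variety $X$ with Kawamata log terminal (klt) singularities and $-K_X$ ample.

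Fano manifolds are rationally connected [3], [19]. But singular Fano varieties enter the stability problem even if one cares only about manifolds. Whether $Hol^\beta_{x_0}(\mathbb P^1,X)$ is nonempty for classes $\beta$ on the boundary of the nef cone, and whether it has unexpected components, are both questions about spheres which avoid the singularities of an auxiliary Fano variety. Mori's method gives no control over the singular points that its spheres meet.

**Conjecture** (Keel–McKernan [16]). *The smooth locus of a Fano variety is rationally connected.*

Keel and McKernan proved this for surfaces, by a long classification. In higher dimensions the closest work is that of Jovinelly, Lehmann and Riedl. They showed that the smooth locus contains free curves of some genus [14]. For terminal Fano varieties they produced rational curves of arbitrarily large degree meeting the singular locus a bounded number of times, and deduced some cases of the conjecture [15]. Our main result is the general case.

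**Theorem 1.** *The smooth locus of every Fano variety is rationally connected.*

**Corollary 2.**

1. *If $(X,B)$ is a projective klt pair with $-(K_X+B)$ nef and big, the smooth locus of $X$ is rationally connected.*
2. *Let $X$ be smooth and projective, and let $B=\sum(1-1/m_i)B_i$ have simple normal crossings, where the $m_i$ are positive integers. If $-(K_X+B)$ is ample, two general points of $X$ lie on a sphere $f$ such that each $f^*B_i$ is divisible by $m_i$.*
3. *The nef cone of curves of a Fano manifold $X$ is spanned by classes of free spheres. Thus every rational class in it has a positive multiple $\beta$ with $Hol^\beta_{x_0}(\mathbb P^1,X)\ne\emptyset$ for general $x_0$.*

Part 2 is Campana's conjecture [4] for klt Fano orbifolds, in its stronger, divisible form.

What is now called the Cohen–Jones–Segal conjecture (see [7]) is the direct analogue of Segal's theorem. It predicts that for a Fano manifold the homology of $Hol^\beta_{x_0}(\mathbb P^1,X)$ approaches that of $\Omega^2_\beta X$ as $\beta$ tends to infinity along a ray in the interior of the nef cone. Theorem 1 turns a birational condition into an obstruction to this.

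**Theorem 3.** *Let $X$ be a Fano manifold of Picard number one. Suppose there is a generically finite morphism $Y\to X$ of degree greater than one, with $Y$ smooth, connected and projective, whose ramification divisor is not big. Then there is a class $\beta\neq0$ such that $Hol^{j\beta}_{x_0}(\mathbb P^1,X)$ is disconnected for very general $x_0$ and all $j\ge1$.*

Multiple covers of lines on a cubic threefold are a familiar instance. The accepted remedy, following Lehmann and Tanimoto [20], is to discard such components and keep the main one. We show that this remedy fails.

Let $X=Gr(2,5)\cap\mathbb P^6$ be the quintic del Pezzo threefold, and let $x_0$ be very general. Let $M_d\subset Hol^d_{x_0}(\mathbb P^1,X)$ be what remains when the multiple covers of lines are discarded. It is smooth, and is the main component in the sense of [20].

**Theorem 4.** *For all large $d$ we have $H^4(M_d;\mathbb Q)\ne0$, whereas $H^4(\Omega^2X;\mathbb Q)=0$.*

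The offending class is carried by a codimension two subvariety of spheres which lift to a triple cover of $X$. It corresponds to a thin set in Manin's conjecture, but it lies inside the main component. Theorem 4 concerns finite degrees, and does not contradict a statement about the limit under general gluing operations. We do not settle whether deleting such subvarieties restores Segal's theorem.

The proof of theorem 1 rests on two ideas. First, suppose a family of discs $z\mapsto\Phi(z,t)$ in the smooth locus develops a bubble at $z=t=0$, while $\Phi(0,t)$ stays at a generic point $x$. Exchanging $z$ and $t$ gives discs which carry the bubble and whose boundaries shrink to $x$. These can be closed up to spheres without touching the singularities. Second, to find such a family we must keep the limiting disc from falling into the singular locus. The klt condition shows that it falls at a bounded rate, whereas bubbles can be made to form arbitrarily fast. The Nullstellensatz then separates the two phenomena.

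In section 1 we show how a bubble gives a sphere. In section 2 we construct the bubbles and prove theorem 1. Corollary 2 and theorem 3 are deduced in section 3. Section 4 proves theorem 4, and does not depend on the others.

## 1. Bubbling germs and holomorphic spheres

A sphere $f$ in a smooth quasiprojective variety $U$ is *free* if $f^*TU$ is globally generated. We use the following standard facts [17, II.3, II.7].

- The general member of a family of spheres dominating $U$ is free, and so is every sphere through a very general point.
- A general deformation of a free sphere avoids any given subset of codimension two.
- A tree of free spheres has unobstructed deformations, and can be smoothed.

Throughout sections 1 and 2, $X$ is a Fano variety of dimension $n$ with smooth locus $U$. Choose $m$ so that $|-mK_X|$ gives a projectively normal embedding $X\subset\mathbb P^N$. Let $V\subset\mathbb C^{N+1}$ be the affine cone, and let $V^\circ\subset V\setminus0$ be the preimage of $U$. Fix a nonzero effective Weil divisor $D$ on $X$, and let $\hat D\subset V$ be the cone on its support.

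Let $k\subset\mathbb C$ be a countable algebraically closed field over which these data are defined. A point of a $k$-variety, with values in an extension of $k$, is *generic* if it lies on no proper subvariety defined over $k$.

**Definition 2.** A *bubbling germ* is a vector $\Phi\in\mathbb C[[z,t]]^{N+1}$ with the following properties.

1. $\Phi$ maps the punctured spectrum of $\mathbb C[[z,t]]$ into $V^\circ$.
2. $\Phi(0,t)=\varphi(t)\hat x$, where $\varphi\in\mathbb C[[t]]$ and $\hat x\in V(\mathbb C)$ is generic.
3. $\Phi(\zeta(t),t)\in\hat D$ for some $\zeta\in t\,\mathbb C[[t]]$.

**Proposition 5.** *If a bubbling germ exists, there is a free sphere $g:\mathbb P^1\to U$ with $\deg g^*D>0$.*

*Proof.* Let $x\in U$ be the image of $\hat x$. By property 1, $\varphi\ne0$. Since $x\notin D$, properties 2 and 3 give $\zeta\ne0$ and $\Phi(0,0)=0$. So $\varphi$ vanishes to some order $j\ge1$. Consider the rings

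$$A=\mathbb C[w][[\epsilon]],\qquad A'=\mathbb C[w^{-1}][[\epsilon]],\qquad A''=\mathbb C[w,w^{-1}][[\epsilon]],$$

which describe two discs and their common boundary. Put

$$F(w,\epsilon)=\epsilon^{-j}\,\Phi\big(\zeta(\epsilon^{j+1}),\ \epsilon^{j+1}+\epsilon w\big).$$

As $\Phi\equiv\varphi(t)\hat x \pmod z$, we have $F\in A^{N+1}$ and

$$F\equiv c\,w^j\hat x\pmod\epsilon,\qquad c\neq0.\tag{1.1}$$

Our substitution sends $z$ to a unit of $A[1/\epsilon]$. Hence

$$F\text{ maps }\operatorname{Spec}A[1/\epsilon]\text{ into }V^\circ,\quad\text{and}\quad F(0,\epsilon)\in\hat D.\tag{1.2}$$

So $F$ is a disc in $U$ meeting $D$, whose boundary is infinitesimally close to $x$. We close it up by a formal version of gluing with a dominating spray [12]. The spray comes from moving the generic point $x$.

Let $y=(y_1,\dots,y_n)$ be étale coordinates on a neighborhood of $x$ in $U$, defined over $k$. The numbers $\eta_i=y_i(x)$ are algebraically independent over $k$. So there are commuting $k$-derivations $\partial_1,\dots,\partial_n$ of $\mathbb C$ with $\partial_i\eta_l=\delta_{il}$. Let them act on $A''$ through the coefficients. For $\xi\in(\epsilon A)^n$ define

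$$\tau_\xi(a)=\sum_\alpha\frac{\xi^\alpha}{\alpha!}\,\partial^\alpha a .$$

This is a ring endomorphism of $A''$. It preserves $A$, fixes $k$, $w$ and $\epsilon$, and is the identity modulo $\epsilon$. The ideals of $V$, $V\setminus V^\circ$ and $\hat D$ are defined over $k$. Therefore $\tau_\xi F$ again satisfies (1.1) and (1.2).

By (1.1), $y(F)=\eta+\epsilon h$ with $h\in(A'')^n$. Thus

$$y(\tau_\xi F)=\eta+\xi+\epsilon\,\tau_\xi h .$$

Write $a_+$ for the part of $a\in A''$ involving nonnegative powers of $w$. The map $\xi\mapsto-\epsilon(\tau_\xi h)_+$ is an $\epsilon$-adic contraction of $(\epsilon A)^n$. Let $\xi$ be its fixed point, and put $F'=\tau_\xi F$. Then $y(F')\in(A')^n$. As $y$ is étale, there is a unique $\gamma\in U(A')$ reducing to $x$ with $y(\gamma)=y(F')$, and it agrees with $[F']$ over $A''$.

Say $\hat x_0\neq0$. By Weierstrass preparation we may divide $F'$ by a unit of $A$ so that $F'_0$ is a monic polynomial in $w$, congruent to $w^j$ modulo $\epsilon$. Every $F'_i$ then lies in $A\cap F'_0A'$, so is a polynomial in $w$ of degree at most $j$. These polynomials define a sphere $g$ over the valued field $\mathbb C((\epsilon))$. Its points with $|w|\le1$ map to $U$ by (1.2). Its points with $|w|\ge1$ map to $U$ because there it is given by $\gamma$. Finally $g(0)\in D$, and $g(\infty)$ is generic since it specializes to $x$.

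The closure of $g$ in the $k$-scheme $\operatorname{Mor}(\mathbb P^1,U)$ is therefore a family dominating $U$, of positive degree on $D$. Its general complex member is free. □

## 2. Proof of theorem 1

We start from the following theorem of Jovinelly, Lehmann and Riedl [14].

**Theorem 6.** *There are a smooth connected projective curve $C$ and a morphism $f_0:C\to U$ such that $f_0^*TU$ is ample.*

Fix such a curve, of genus $g_C$. Our main technical result is the following.

**Theorem 7.** *If $\deg f_0^*D>0$, then a bubbling germ exists.*

We first make some choices. Take a point $p\in C$, a local parameter $w$ at $p$, and a nonconstant regular function $z$ on $C\setminus p$ whose zeros $p_1,\dots,p_e$ are simple.

Choose homogeneous equations $G=(G_1,\dots,G_{N-n})$ vanishing on $V$, with a maximal Jacobian minor $J$ which is not identically zero on $V$. Then $V$ is an irreducible component of $\{G=0\}$. Choose a homogeneous multiple $\Delta$ of $J$, not identically zero on $V$, such that

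$$\{G=0,\ \Delta\ne0\}\subset V^\circ,\qquad \operatorname{div}_X(\Delta)\ge D.\tag{2.1}$$

Let $\ell=\deg\Delta$. Enlarge $k$ so that all of these, and $f_0$, are defined over it. Finally fix a generic point $(\hat x_0,\dots,\hat x_e)$ of $V^{e+1}$, with image $(x_0,\dots,x_e)\in U^{e+1}$.

Our first lemma is Mori's Frobenius trick, in a situation where the result lifts to characteristic zero.

**Lemma 8.** *Let $\Sigma$ be an effective divisor on $C$. For arbitrarily large integers $q$ there is a morphism $f:C\to U$ with $H^1(C,f^*TU(-\Sigma))=0$ and $\deg f^*D=q\deg f_0^*D$.*

*Proof.* Spread the data out over a finitely generated subring of $\mathbb C$, so that $U$ remains smooth and $f_0^*TU$ remains ample. At a closed point, compose $f_0$ with a power of the Frobenius endomorphism of the curve, of degree $q$. An ample bundle on a curve is $p$-ample [13, 7.3], so the stated $H^1$ vanishes for large $q$. The relative scheme of morphisms is smooth over the base at this map. The map therefore generizes to characteristic zero, preserving the vanishing and the degree. □

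The next lemma is the only further use we make of the klt condition. It says that a rational curve which is a limit of discs in $V^\circ$, and has nearly the expected number of moduli, has bounded contact with $\{\Delta=0\}$ at infinity.

**Lemma 9.** *There is a constant $c>0$ with the following property. Let $\kappa\supset k$ be a field, put $\Lambda=\kappa[w][[t]]$, and let $F\in\Lambda^{N+1}$ map $\operatorname{Spec}\Lambda[1/t]$ into $V^\circ$. Suppose that the reduction $\bar F\in\kappa[w]^{N+1}$ has degree at most $d$, that $\bar F(0)$ is a generic point of $V$, and that the coefficients of $\bar F$ generate a field of transcendence degree $r$ over $k$. Then*

$$c\,\big(\ell d-\deg\Delta(\bar F)\big)\le d-m(r-n-1).$$

*Proof.* The variety $V^\circ$ is the complement of the zero section in $mK_U$. It therefore carries a tautological nowhere vanishing $m$-canonical form $\Omega$, of weight one under scaling. The cone $V$ is klt [18, Proposition 42].

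Let $k$-derivations of $\kappa$ act on polynomials and power series through their coefficients. For such derivations $\delta_0,\dots,\delta_n$ consider

$$W=\Omega_{\bar F}(\delta_0\bar F,\dots,\delta_n\bar F)\in\kappa(w).$$

The same expression formed with $F$ lies in $\Lambda[1/t]$. It also lies in the local ring $\Lambda_{(t)}$, because $\bar F(0)\in V^\circ$. So it lies in $\Lambda$, and its reduction $W$ is a polynomial. We estimate $\deg W$ from both sides.

The vector fields $\delta\bar F$ form a $\kappa$-vector space of dimension $r$. They are tangent to $V$, and they span its tangent space at $w=0$. So inside the constant sheaf $\kappa(w)^{N+1}$ they generate a vector bundle $\mathcal E$ of rank $n+1$ on $\mathbb P^1_\kappa$. As $\mathcal E$ is globally generated,

$$\deg\mathcal E=h^0(\mathcal E)-n-1\ge r-n-1 .$$

Now $W$ is the product of $(\delta_0\bar F\wedge\dots\wedge\delta_n\bar F)^m$ with a fixed nonzero rational section of $(\det\mathcal E)^{-m}$. For general $\delta_i$, the zeros of the wedge avoid $\infty$ and the divisor of that section. Hence $W\neq0$ and

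$$\deg W\ge m(r-n-1).\tag{2.2}$$

For the upper bound, take a log resolution of $(V,\operatorname{div}\Delta)$ which is an isomorphism over $\{\Delta\neq0\}$. In suitable local coordinates on it, and up to units,

$$\Omega=\prod_{i\le h}y_i^{a_i}\cdot\Big(\bigwedge_{i\le h}\frac{dy_i}{y_i}\wedge\bigwedge_{i>h}dy_i\Big)^m,\qquad \Delta=\prod_{i\le h}y_i^{b_i}.$$

Because $V$ is klt, all $a_i$ are positive. Choose $c>0$ with $a_i\ge cb_i$ for each of the finitely many boundary divisors.

The arc $\gamma(u)=u^d\bar F(1/u)$ lifts to the resolution. Each $\delta(y_i(\gamma))/y_i(\gamma)$ with $i\le h$ is regular at $u=0$, since $\delta u=0$. Therefore

$$d-\deg W=\operatorname{ord}_u\Omega_\gamma(\delta_0\gamma,\dots,\delta_n\gamma)\ \ge\ c\operatorname{ord}_u\Delta(\gamma)=c\,\big(\ell d-\deg\Delta(\bar F)\big),$$

where both equalities come from homogeneity. Combine this with (2.2). □

We now construct discs which bubble much faster than they approach $\{\Delta=0\}$. Recall that a monic polynomial over a local ring is *distinguished* if its lower coefficients lie in the maximal ideal.

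**Lemma 10.** *There is an integer $s_0$ such that for every $\nu>0$ one can find a complete discrete valuation ring $\mathcal O\supset\mathbb C$ with valuation $v$, a point $F\in V(\mathcal O[[z]])$, a distinguished polynomial $Q\in\mathcal O[z]$ of degree at most $s_0$, and a root $\zeta\in\mathcal O$ of $Q$, with the following properties.*

1. *$F$ takes every root of $Q$ into $V^\circ$.*
2. *$F(0)$ is a nonzero multiple of one of $\hat x_1,\dots,\hat x_e$, and $F(\zeta)\in\hat D$.*
3. *$\Delta(F)$ is a unit multiple of $uQ$, where $0\ne u\in\mathcal O$ and $v(\zeta)>\nu\,v(u)$.*

*Proof.* Apply lemma 8 with $\Sigma=p+p_1+\dots+p_e$. We obtain a component of $\operatorname{Mor}(C,U)$ which dominates $U^{e+1}$ under evaluation at $\Sigma$, and on which $b=\deg f^*D$ is as large as we please. Put $d=\deg f^*\mathcal O(1)$, so that $b\le\ell d$. The component has dimension $d/m+n(1-g_C)$.

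Being defined over $k$, the component contains maps with $f(p)=x_0$ and $f(p_i)=x_i$. On these maps consider the nowhere vanishing regular function

$$\Pi(f)=\prod_{P\in f^*D}z(P).$$

Fix the value of $\Pi$ and the isomorphism class of $\mathcal L=f^*\mathcal O(1)$. This leaves an irreducible family $M$ with

$$\dim M\ge d/m-c_1,\tag{2.3}$$

where $c_1=ng_C+ne+g_C+1$ does not depend on $d$.

Trivialize $\mathcal L$ near the points of $\Sigma$. Each member of $M$ is given by a unique $F\in H^0(\mathcal L)^{N+1}$ with $F(p)=\hat x_0$. Expand it at $p$ as $F=\sum a_jw^j$. A section of $\mathcal L$ is determined by its first $d+1$ Taylor coefficients, so $a_1,\dots,a_d$ embed $M$ in an affine space. Give $a_j$ weight $j$, and take the closure of $M$ in the resulting weighted projective space. For large $d$ it has a divisor at infinity.

Choose a discrete valuation centered at the generic point of that divisor. After completion and a finite extension we obtain $\mathcal O=\kappa[[t]]$, with $\mathbb C\subset\kappa$, and an element $\lambda$ of valuation $\rho>0$. The generic member $F$ of $M$ has all $\lambda^ja_j$ integral for $j\le d$, and their reductions have transcendence degree at least $\dim M-1$ over $\mathbb C$. We may assume that the points of $f^*D$ are rational over the fraction field of $\mathcal O$.

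The coefficients $a_j$ with $j>d$ are $\mathbb C$-linear combinations of $a_0,\dots,a_d$. Hence $F(\lambda w)$ lies in $\kappa[w][[t]]^{N+1}$, and its reduction $\bar F$ has degree at most $d$. It describes the restriction of $f$ to the disc

$$\mathbb D=\{v(w)\ge\rho\}$$

around $p$, so lemma 9 applies. By (2.3), the number

$$s=\ell d-\deg\Delta(\bar F)$$

is at most $m(c_1+n+2)/c$. Let $s_0$ be an integer exceeding this bound. The section $\Delta(F)$ has $\ell d$ zeros on the curve, of which $\deg\Delta(\bar F)$ lie in $\mathbb D$. So only $s$ lie outside $\mathbb D$.

By (2.1), all but at most $s_0$ of the $b$ points of $f^*D$ therefore lie in $\mathbb D$, where $v(z)\le-\rho$. But $\Pi(f)$ is a nonzero complex number, so the values of $v(z)$ at these $b$ points add up to zero. Consequently one of the remaining points has coordinate $z=\zeta$ with

$$v(\zeta)\ge\frac{b-s_0}{s_0}\,\rho.\tag{2.4}$$

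For $b>s_0$ this point specializes to some $p_i$.

Now replace $F$ by $\lambda^dF$, which lies in $H^0(\mathcal L)^{N+1}\otimes\mathcal O$. Write $\Delta(F)=uS$, where $u\in\mathcal O$ and $S\in H^0(\mathcal L^\ell)\otimes\mathcal O$ has nonzero reduction. The coefficient of $w^{\ell d-s}$ in $\Delta(F)$ has valuation exactly $s\rho$. Hence

$$v(u)\le s_0\rho.\tag{2.5}$$

Expand $F$ and $S$ at $p_i$ in the local parameter $z$. By Weierstrass preparation, $S$ is a unit times a distinguished polynomial $Q$. Its roots are zeros of $\Delta(F)$ outside $\mathbb D$, so $\deg Q\le s_0$, and $\zeta$ is one of them. Properties 1 and 2 hold because $f$ maps into $U$ and $f(p_i)=x_i$. Property 3 follows from (2.4) and (2.5) when $b$ is large. □

*Proof (theorem 7).* We replace the discs of lemma 10 by points of a fixed finite dimensional space, using a truncation like the one in Drinfeld's proof of the formal arc theorem [8].

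For $s\le s_0$ and $1\le i\le e$, let $\mathcal W_{s,i}$ be the set of triples $(Q,P,\zeta)$, where $Q$ is a monic polynomial in $z$ of degree $s$, $P$ is a vector of polynomials of degree at most $3s$, and $\zeta$ is a root of $Q$, subject to the following conditions:

- $zQ^3$ divides $G(P)$, and $Q$ divides $\Delta(P)$;
- $P$ takes every root of $Q$ into $V^\circ$;
- $P(0)$ is a nonzero multiple of $\hat x_i$, and $P(\zeta)\in\hat D$.

This is a constructible subset of a complex affine space. Let $\mathbf u$ be the constant term of the quotient in the division of $\Delta(P)$ by $Q$. It is a polynomial function on that affine space.

Given a disc from lemma 10, let $P$ be the remainder of $F$ on division by $zQ^3$. Then $(Q,P,\zeta)$ has coordinates in $\mathcal O$, and over the fraction field it is a point of some $\mathcal W_{s,i}$. Moreover $v(\mathbf u)=v(u)$. One set $\mathcal W=\mathcal W_{s,i}$ occurs for arbitrarily large $\nu$. Thus no power $\mathbf u^\nu$ is divisible by $\zeta$ in the coordinate ring of the closure $\overline{\mathcal W}$. By the Nullstellensatz, $\overline{\mathcal W}$ has a complex point with

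$$\zeta=0,\qquad \mathbf u\ne0 .$$

Approach this point along a curve in $\mathcal W$. We get a triple $(Q,P,\zeta)$ over $\mathbb C[[t]]$, lying in $\mathcal W$ over $\mathbb C((t))$, for which $\zeta(0)=0$ and $\mathbf u$ is a unit.

In $\mathbb C[[z,t]]$, the element $\Delta(P)$ is now a unit times $Q$. In particular $J(P)$ divides $Q$. Tougeron's implicit function theorem [23, III.3.2] says that if $G(P)\equiv0$ modulo $J(P)^2I$ for a proper ideal $I$, then $G$ has a zero congruent to $P$ modulo $J(P)I$. Taking $I=(zQ^3/J(P)^2)$, we obtain $\Phi$ with

$$G(\Phi)=0,\qquad \Phi\equiv P\pmod{zQ^2}.$$

Then $\Delta(\Phi)$ is also a unit times $Q$. By (2.1), $\Phi$ maps the complement of $\{Q=0\}$ into $V^\circ$. As $Q$ is monic, a height one prime containing $Q$ does not contain $t$, and so corresponds to a root of $Q$ over $\mathbb C((t))$. There $\Phi=P$ takes its value in $V^\circ$. This proves property 1 of definition 2. Properties 2 and 3 hold because $\Phi$ agrees with $P$ at $z=0$ and at $z=\zeta$. □

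We can now finish the proof of theorem 1. What remains is a standard quotient argument (compare [17, IV.4]).

*Proof (theorem 1).* For each irreducible component $\mathcal M$ of the space of free spheres in $U$, constant ones included, let $Z(\mathcal M)\subset U\times U$ be the closure of the set of pairs $(g(\infty),g(0))$. It is irreducible and symmetric, and it contains the diagonal. Choose $\mathcal M$ so that $Z=Z(\mathcal M)$ has the largest dimension. We must show that $Z=U\times U$.

Suppose $g\in\mathcal M$ meets a free sphere $g'$. Their union is unobstructed, so it lies in the closure of a single component $\mathcal M''$. Since $g'$ can follow any small deformation of $g$, we have $Z\subset Z(\mathcal M'')$, and so the two are equal. Thus any two points of $g\cup g'$ form a pair in $Z$.

It follows that $Z(\mathcal M')\subset Z$ for every $\mathcal M'$. It also follows that for general $(x,y)\in Z$ the fibers satisfy $Z_y\subset Z_x$, and hence $Z_y=Z_x$ by symmetry. The rational map $x\mapsto \overline{Z_x}$ to the Hilbert scheme of $X$ therefore takes the same value at both members of any pair in $Z$ at which it is defined.

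Assume that $Z\ne U\times U$. This rational map is then nonconstant, as $x\in Z_x$. So there is a nonconstant rational function $h$ on $X$ which is constant on the general member of every family of free spheres in $U$. Let $D$ and $D'$ be its divisors of zeros and poles.

Lemma 8, with $\Sigma$ a pair of points, gives curves through two general points of $U$. The function $h$ is nonconstant on these, so $\deg f_0^*D>0$. By theorem 7 and proposition 5 there is a free sphere $g$ in $U$ with $\deg g^*D>0$. A general deformation of $g$ avoids $D\cap D'$ and meets $D$ without lying in it. So $h$ is nonconstant on it, which is a contradiction. □

## 3. Fano orbifolds and Fano manifolds

We use one observation repeatedly. If $X\dashrightarrow X'$ is a birational contraction, its inverse is an open embedding outside a subset of codimension two. So general free spheres in the smooth locus of $X'$ are also free spheres in the smooth locus of $X$.

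*Proof (corollary 2).* For part 1, pass to a small $\mathbb Q$-factorialization of $X$, which is a Mori dream space [2]. Run a minimal model program for $-K_X$ and take the ample model. Birational contractions preserve the existence of a klt log Fano boundary, so the result is a Fano variety. Now apply theorem 1.

For part 2, put $L=-(K_X+B)$ and

$$W=\operatorname{Spec}\bigoplus_{j\ge0}H^0(X,\lfloor jL\rfloor).$$

The pullback of $B_i$ under $W\setminus0\to X$ is $m_i$ times a divisor. By the correspondence between klt cones and log Fano quotients [18, Proposition 42], $W$ is klt, and hence so is $W\times\mathbb C^2$.

Let $\mathbb C^*$ act on the second factor with weight one. The diagonal action is free outside codimension two. By the same correspondence, $X'=(W\times\mathbb C^2\setminus0)/\mathbb C^*$ is a Fano variety. Its smooth open subset

$$U'=\big((W_{\rm reg}\setminus0)\times(\mathbb C^2\setminus0)\big)/\mathbb C^*$$

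has complement of codimension at least two, so is rationally connected by theorem 1. The morphism $U'\to X$ is dominant, and pulls $B_i$ back to $m_i$ times a Cartier divisor. Project the spheres of $U'$ to $X$.

For part 3, the nef cone of curves has finitely many extremal rays. Each is spanned by the pullback of a curve in a general fiber of a Mori fiber space $X'\to S$, where $X\dashrightarrow X'$ is a birational contraction [2, 1.3.5], [1]. That fiber is a Fano variety. Free spheres in its smooth locus are free in $X'$, so they give free spheres in $X$ spanning the ray. Sums of these classes are realized by joining spheres at a general point and smoothing. □

*Proof (theorem 3).* Let $\pi:Y\to X$ be the morphism, with ramification divisor $R=K_Y-\pi^*K_X$. As $-\pi^*K_X$ is nef and big, it is $\mathbb Q$-linearly equivalent to $A+B$, with $A$ ample and $(Y,B)$ klt. Since $R$ is effective and not big, $K_Y+B+tA$ is pseudoeffective exactly when $t\ge1$.

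The minimal model program for $K_Y+B$ with scaling of $A$ therefore ends in a Mori fiber space, on whose fibers the transform of $R$ is numerically trivial [2], [1]. Apply part 1 of corollary 2 to a general fiber. We obtain a nonconstant free sphere $g$ in $Y$ with $\deg g^*R=0$, and we may take it to be disjoint from $R$. Let $\beta$ be the class of $\pi g$.

Compose $g$ with a self map of $\mathbb P^1$ of degree $j$, and let $\mathcal M$ be the component of $\operatorname{Mor}(\mathbb P^1,X)$ containing its image. As $\pi$ is étale along $g$, a general $f\in\mathcal M$ lifts to $Y$. Let $S(f)\subset\pi^{-1}(f(\infty))$ be the nonempty set of base points of its lifts.

Since $X$ is simply connected, $\pi$ has a nonzero branch divisor. This divisor is ample, and a general $f$ meets it transversally at general points. So the pullback of $\pi$ by $f$ is ramified, and $S(f)$ is a proper subset.

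If the general fiber of the evaluation $\mathcal M\to X$ at $\infty$ were irreducible, $S(f)$ would generically depend only on $f(\infty)$. It would then be invariant under the monodromy of $\pi$, which is transitive. So this fiber is reducible. For very general $x_0$ the space $Hol^{j\beta}_{x_0}(\mathbb P^1,X)$ is smooth, and it is therefore disconnected. □

**Remark.** The converse direction is known: a component of free spheres whose evaluation map has reducible general fibers gives such a cover, by Stein factorization [20].

## 4. The quintic del Pezzo threefold

In this section $X=Gr(2,5)\cap\mathbb P^6$, with hyperplane class $H$ and $-K_X=2H$. It is simply connected and has the rational cohomology ring of $\mathbb P^3$. So each component of $\Omega^2X$ has the rational homotopy type of $S^5$, and $H^4(\Omega^2X;\mathbb Q)=0$.

We recall the geometry of lines on $X$ from [11]. The universal line is a $\mathbb P^1$-bundle $q:Y\to\mathbb P^2$, and the evaluation $\pi:Y\to X$ is finite of degree three. Its ramification divisor $R$ is the preimage under $q$ of a smooth conic, and the lines indexed by points off this conic are free. The branch divisor $B$ lies in $|2H|$, and $\pi^*B=2R+R'$.

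Let $y_1,y_2,y_3$ be the preimages of the very general point $x_0$. All spheres based at $x_0$ or at $y_1$ are free. So $Hol^d_{x_0}(\mathbb P^1,X)$ is smooth of dimension $2d$. The multiple covers of the three lines through $x_0$ form three of its connected components, and $M_d$ is the rest. Define

$$T_d=\{\pi c\ :\ c\in Hol_{y_1}(\mathbb P^1,Y),\ \deg(\pi c)=d,\ \deg(qc)=1\}.$$

It is closed in $Hol^d_{x_0}(\mathbb P^1,X)$ because $\pi$ is finite. The lift $c$ is unique, the map $c^*TY\to(\pi c)^*TX$ is injective, and $-K_Y\cdot c=2d-2$. Thus $T_d$ is a submanifold of complex codimension two. To prove theorem 4 it suffices to prove the following.

**Proposition 11.** *For large $d$ there is a rational $4$-cycle in $M_d$ whose intersection number with $T_d$ is nonzero.*

We will build the cycle by attaching many lines to a small sphere linking $T_{d_0}$. Sections of $q$ of high degree over a general line in $\mathbb P^2$ are free, and sweep out pairs of general points. Fix a general such section $c$ through $y_1$, and put $f_0=\pi c\in M_{d_0}$. Since $c\cdot R'=2d_0-4>0$, the sphere $f_0$ crosses $B$ transversally at a point around which the two sheets other than $c$ are exchanged.

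Let $\{f_s\}_{s\in\mathbb B}$ be a small closed ball, centered at $f_0$, in a smooth algebraic surface transverse to $T_{d_0}$. Lifts of the $f_s$ to $Y$ form a proper family. So if $\mathbb B$ is small, no $f_s$ with $s\ne0$ has a lift based at $y_1$.

Let $\Gamma_s$ be the space of triples $(z,y,v)$, where $z\in\mathbb C$, $\pi(y)=f_s(z)\notin B$, and $v$ is a nonzero tangent vector at $y$ to the fiber of $q$. It is a $\mathbb C^*$-bundle over a threefold covering of a punctured plane. For $s\neq0$ the monodromy of this covering fixes no sheet, so $\Gamma_s$ is connected.

Let $P_m\to\mathbb B$ be the space whose fiber over $s$ consists of ordered $m$-tuples in $\Gamma_s$ with distinct $z$-coordinates. Write $\partial P_m$ for the part over the $3$-sphere $\partial\mathbb B$.

**Lemma 12.** *For large $m$, the group $H^3(\partial P_m;\mathbb Q)$ is spanned by classes pulled back along the $m$ forgetful maps $\partial P_m\to\partial P_{m-1}$.*

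*Proof.* It is enough to show that $m\mapsto H^3(\partial P_m;\mathbb Q)$ is a finitely generated FI-module. Finite generation passes to subquotients and extensions [5].

Stratify $\partial\mathbb B$ by finitely many contractible submanifolds on which the cardinality of $f_s^{-1}(B)$ is constant. Over each stratum all the $P_m$ are compatibly trivial. As $\partial P_m\to\partial\mathbb B$ is a submersion, the Gysin sequences of the stratification reduce us to the cohomology of a single fiber, in each degree.

That fiber is the preimage of the configuration space of $\mathbb C$ under the submersion $\Gamma_s^m\to\mathbb C^m$. Following Totaro [22], consider the Leray spectral sequence of its inclusion in $\Gamma_s^m$. The term $E_2^{a,b}$ is a sum over the partitions of $\{1,\dots,m\}$ into $m-b$ blocks. Each summand is $H^a$ of the corresponding diagonal, tensored with a finite dimensional space depending only on the blocks of size at least two.

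A singleton block contributes a factor $\Gamma_s$ to the diagonal, and $\Gamma_s$ is connected. So by the Künneth formula, $E_2^{a,b}$ is spanned by classes involving at most $a+2b$ indices. It is therefore finitely generated, and the lemma follows. □

*Proof (proposition 11).* Near $z=\infty$, the sheets through $y_1$ and $y_2$ give two holomorphic families of points $\sigma(s,z)$ and $\sigma'(s,z)$ of $\Gamma_s$, defined for all $s\in\mathbb B$. Fix distinct large numbers $z_1,\dots,z_m$. For $I\subset\{1,\dots,m\}$, let $\sigma_I:\mathbb B\to P_m$ be the section whose $i$-th entry is $\sigma'(s,z_i)$ if $i\in I$, and $\sigma(s,z_i)$ otherwise. Consider the chain

$$\alpha=\sum_I(-1)^{|I|}\sigma_I(\mathbb B).$$

Every forgetful map sends $\alpha$ to zero. So for large $m$, lemma 12 shows that $\partial\alpha=\partial\alpha'$ for some rational chain $\alpha'$ in $\partial P_m$. Thus $\alpha-\alpha'$ is a $4$-cycle in $P_m$.

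Put $d=d_0+m$. Let $\bar M$ be the space of genus zero stable maps to $\mathbb P^1\times X$ of bidegree $(1,d)$ which have no bubble over $\infty$ and take $\infty$ to $x_0$. A point of $P_m$ determines a comb in $\bar M$, with handle $f_s$ and with the line $q(y)$ attached at $z$ for each entry $(z,y,v)$.

All components of this comb are free. So near it $\bar M$ is a manifold, whose boundary is a normal crossings divisor with one branch for each node. The tensors $\partial_z\otimes v$ are nonzero normal vectors to these branches. They push the cycle of combs off the boundary, to a homologous cycle in $M_d$. It remains to intersect the cycle of combs with the closure $\bar T_d$ of $T_d$.

A comb in $\bar T_d$ lifts to a stable map to $Y$, based at $y_1$ and of degree one over $\mathbb P^2$. Its handle lifts, so $s=0$ and the lifted handle is $c$. Its teeth then have degree zero over $\mathbb P^2$, so they are the fibers of $q$ through the points $c(z_i)$. On our cycle this happens only at the center of the ball $\sigma_\emptyset(\mathbb B)$. That comb does lie in $\bar T_d$, since its lift to $Y$ is a tree of free spheres and can be smoothed.

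So the cycle meets $\bar T_d$ at a single point. This is an isolated intersection of a holomorphic $2$-ball with an analytic set of codimension two, and its multiplicity is positive. This proves the proposition, and with it theorem 4. □
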